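\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,theorem,times}

\def\RR{\mathbb R}
\def\EE{\mathbb E}
\def\PP{\mathbb P}
\def\vphi{\varphi}
\def\eps{\varepsilon}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}}

\begin{document}

\title{Moment Maps and Two-Level Concentration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We replace the weights in Klartag's Poincar\'e inequality for $p$-convex potentials on the orthant by weights of the optimal order, and we strengthen the result to an entropy inequality. It follows that every isotropic, unconditional, log-concave measure satisfies Talagrand's two-level concentration inequality, with a universal constant. The proofs rest on a pointwise bound for the Hessian of a moment map.
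\end{abstract}

\section{Introduction}

Talagrand \cite{tal91} discovered that the product $\mu$ of $n$ symmetric exponential distributions concentrates better than its Poincar\'e inequality predicts. For any Borel set $A \subseteq \RR^n$ of positive measure and any $t>0$,
\begin{equation}
\mu\left(A + \sqrt{t}\, B_2^n + t B_1^n\right) \geq 1 - \frac{e^{-ct}}{\mu(A)},
\label{two_level}
\end{equation}
where $B_p^n$ is the unit ball of $\ell_p^n$ and $c>0$ is a universal constant. A Poincar\'e inequality gives such a bound only for the enlargement $A + tB_2^n$. Maurey \cite{maurey} and Bobkov and Ledoux \cite{BL} found other proofs of (\ref{two_level}), which are based on tensorization.

\medskip Here we obtain (\ref{two_level}) for measures with no product structure. Our starting point is an inequality on the orthant $\RR^n_+ = (0,\infty)^n$. Let $0 < p \leq 1$ and $k = 1/p$. Following Klartag \cite{K13}, we call $\vphi: \RR^n_+ \to (-\infty,\infty]$ {\it $p$-convex} if $\vphi(x_1^k,\ldots,x_n^k)$ is a convex function of $x$. The value $+\infty$ is allowed, so uniform measures on certain non-convex sets are included. Klartag proved \cite[Theorems 1.1 and 6.1]{K13} that if $k>1$ and the probability measure $\mu$ has density $e^{-\vphi}$ with $\vphi$ $p$-convex, then
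\begin{equation}
\Var_\mu(f) \leq \frac{k^2}{k-1} \sum_{i=1}^n \int x_i^2\, |\partial^i f|^2 \, d\mu,
\label{klartag}
\end{equation}
where $\partial^i f = \partial f/\partial x_i$. The weight $x_i^2$ has the right order when $x_i$ is small, but not when it is large. Inequality (\ref{klartag}) is the case $\theta = 0$ of our first result.

\begin{theorem} \label{thm_var}
Let $n \geq 1$, let $k > 1$ be real and set $p = 1/k$. Let $\mu$ be a probability measure on $\RR^n_+$ with density $e^{-\vphi}$, where $\vphi$ is $p$-convex. Denote $m_i = \int x_i^p \, d\mu$. Then for any $0 \leq \theta \leq 1$ and any locally Lipschitz $f: \RR^n_+ \to \RR$,
\begin{equation}
\Var_\mu(f) \leq \frac{k^2}{k-1} \sum_{i=1}^n \int \frac{x_i^2 \, |\partial^i f|^2}{1 - \theta + \theta \frac{k}{k+4} \left( x_i^p/m_i \right)^2} \, d\mu.
\label{eq_var}
\end{equation}
In particular,
\begin{equation}
\Var_\mu(f) \leq \left(1 + \frac{4}{k}\right) \frac{k^2}{k-1} \sum_{i=1}^n m_i^2 \int x_i^{2-2p}\, |\partial^i f|^2 \, d\mu.
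\label{eq_var1}
\end{equation}
\end{theorem}

For $\theta = 1/2$ the weight is comparable to $\min\{x_i^2, m_i^2 x_i^{2-2p}\}$, which is the optimal order both at zero and at infinity. The constant in (\ref{eq_var1}) is optimal up to the factor $1 + 4/k$. The next theorem upgrades the variance to the entropy $\Ent_\mu(F) = \int F \log F \, d\mu - \int F d\mu \cdot \log \int F d\mu$.

\begin{theorem} \label{thm_ent}
Let $\mu, k, p$ and $m_i$ be as in Theorem \ref{thm_var}. Let $f: \RR^n_+ \to \RR$ be bounded and locally Lipschitz, with
$$ m_i\, x_i^{1-p}\, |\partial^i f(x)| \leq \frac{1-p}{50} \qquad \text{for all } i \text{ and almost all } x. $$
Then
$$ \Ent_\mu(e^f) \leq \frac{50\, k^2}{k-1} \sum_{i=1}^n m_i^2 \int x_i^{2-2p}\, |\partial^i f|^2 e^f \, d\mu. $$
\end{theorem}

Apart from the number $50$, both the hypothesis and the conclusion have the optimal dependence on $k$. What matters most is that each partial derivative is constrained separately, while the Euclidean length of the gradient is unrestricted.

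\medskip A function on $\RR^n$ is {\it unconditional} if it depends only on $|x_1|,\ldots,|x_n|$, and a measure is unconditional if its density is. A function on $\RR^n_+$ is {\it increasing} if it is non-decreasing in each variable. For increasing potentials we can pass to the whole space, and we can also reach the endpoint $p=1$.

\begin{theorem} \label{thm_unc}
Let $0 < p \leq 1$. Let $\mu$ be a probability measure on $\RR^n$ with density $e^{-\vphi}$, where $\vphi$ is unconditional and $\vphi|_{\RR^n_+}$ is increasing and $p$-convex. Denote
$$ m_i = \int |x_i|^p \, d\mu, \qquad w_i(x) = m_i \left( m_i^{1/p} + |x_i| \right)^{1-p}. $$
There are $c_p, C_p > 0$, depending only on $p$, such that for any bounded, locally Lipschitz $f$ with $\max_i w_i |\partial^i f| \leq c_p$ almost everywhere,
\begin{equation}
\Ent_\mu(e^f) \leq C_p \sum_{i=1}^n \int w_i^2\, |\partial^i f|^2 e^f \, d\mu.
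\label{eq_unc}
\end{equation}
Moreover, $\Var_\mu(f) \leq 2C_p \sum_i \int w_i^2 |\partial^i f|^2 d\mu$ for any locally Lipschitz $f$.
\end{theorem}

The corresponding weight in \cite[Theorem 1.3]{K13} grows like $x_i^2$. The case $p=1$ covers all unconditional log-concave measures, and then the weights $w_i$ are constant. Recall that a measure is {\it isotropic} if it has mean zero and identity covariance.

\begin{corollary} \label{cor_tal}
Every isotropic, unconditional, log-concave probability measure $\mu$ on $\RR^n$ satisfies (\ref{two_level}), with a universal constant $c > 0$.
\end{corollary}

Let us compare these statements with earlier work. Kolesnikov and Milman \cite{KM} recovered the case $k=2$ of (\ref{klartag}) through product metrics, and obtained weighted entropy inequalities under additional assumptions on the potential. Cordero-Erausquin and Gozlan \cite{CG} proved weighted Poincar\'e and transport inequalities in which the weights are conditional moments. Recently Mikulincer and Zadik \cite{MZ} proved the Kannan--Lov\'asz--Simonovits (KLS) conjecture for unconditional measures. The general case was then proved by Bizeul, Klartag and Lehec \cite{BKL}, building on a criterion of Song and Zhang, and Balasubramanian and Kasiviswanathan \cite{BK} obtained the constant $25$. Since $\mu$ is log-concave in the variables $x_i^p$, the KLS theorem yields the Poincar\'e inequalities above with unspecified constants. In (\ref{eq_var1}), however, the bound of \cite{BK} would put at least $25$ in place of $1 + 4/k$. We use none of these results.

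\medskip The entropy inequalities and Corollary \ref{cor_tal} go beyond the KLS theorem. A Poincar\'e inequality implies an inequality like (\ref{eq_unc}) only under a bound on the Euclidean norm of $\nabla f$, see \cite{BL}. In fact, (\ref{two_level}) fails for the product exponential measure once it is rotated so that one factor lies along $(1,\ldots,1)$, although its Poincar\'e constant is unchanged. For linear functionals, the tail bound contained in Corollary \ref{cor_tal} is due to Bobkov and Nazarov \cite{BN}. In view of their bound, Corollary \ref{cor_tal} is predicted by the infimum convolution conjecture of Lata{\l}a and Wojtaszczyk \cite{LW}, who verified the conjecture for log-concave product measures and for $\ell_p$-balls. Another consequence of that conjecture, the log-Sobolev inequality for subgaussian log-concave measures, is proved in \cite{openai}; it does not apply to measures with exponential tails. To our knowledge, Corollary \ref{cor_tal} is new. We do not prove the full conjecture, even in the unconditional case (see Remark \ref{rem_open}).

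\medskip The proofs combine two observations. First, in the variables $y_i = x_i^p/m_i$, the Hessian of the moment map is at most $Y/(k-1)$, where $Y = \diag(y_1,\ldots,y_n)$. This is shown in Section \ref{sec_max}. Second, this bound yields Euclidean estimates for vector fields whose Jacobian matrix becomes symmetric after conjugation by $Y^{1/2}$. Such fields arise from a Neumann problem in Section \ref{sec_boch}, where Theorem \ref{thm_var} is proved, and from a transportation problem in Section \ref{sec_trans}, where Theorem \ref{thm_ent} is proved. Section \ref{sec_ex} discusses optimality, and Section \ref{sec_signs} contains the proofs of Theorem \ref{thm_unc} and Corollary \ref{cor_tal}. We write $|M|_{HS}$ and $\|M\|$ for the Hilbert--Schmidt norm and the operator norm of a matrix $M$.

\section{A Maximum Principle for the Moment Map}
\label{sec_max}

We call a probability measure $\nu$ {\it regular} if it has density $e^{-W}$ on a bounded, open, convex set $K$ with smooth boundary, where $\overline{K} \subset \RR^n_+$ and $W$ is smooth and convex near $\overline{K}$. Fix such a measure, and let $b = (b_1,\ldots,b_n)$ be its barycenter.

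\medskip We use the following facts on moment measures, see Berman and Berndtsson \cite{BB}, Cordero-Erausquin and Klartag \cite{CK}, and Klartag \cite{K14}. There is a smooth, convex function $\psi: \RR^n \to \RR$ such that
$$ u \mapsto y(u) = b + \nabla \psi(u) $$
is a diffeomorphism of $\RR^n$ onto $K$ which pushes the probability measure $e^{-\psi(u)} du$ forward to $\nu$. Moreover, the positive-definite matrix $H = \nabla^2 \psi$ is bounded on $\RR^n$, by the main theorem of \cite{K14}.

Define $\tau$ on $K$ by $\tau(y(u)) = H(u)$. Integrating $\partial_i [ g(y(u)) e^{-\psi(u)} ]$ over $\RR^n$ gives Fathi's identity \cite{fathi},
\begin{equation}
\int (y_i - b_i)\, g \, d\nu = \int \langle \tau e_i, \nabla g \rangle \, d\nu,
\label{stein}
\end{equation}
for $g$ smooth on $\overline{K}$. Since $\tau$ is bounded, (\ref{stein}) extends by density to all $g \in W^{1,1}(K)$.

\medskip The change of variables formula reads $\log \det H = W(y) - \psi$. Write $(\psi^{j\ell}) = H^{-1}$ and set
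$$ L = \sum_{j,\ell} \psi^{j\ell} \partial_j \partial_\ell - \sum_j (\partial_j W)(y) \, \partial_j, $$
an elliptic operator in the variable $u$. Differentiating the formula once and twice, as in \cite{K14, CK26}, we find that
\begin{equation}
L y_i = -(y_i - b_i), \qquad LH = -H + H (\nabla^2 W) H + Q.
\label{LH}
\end{equation}
Here $Q$ is the Gram matrix of the matrices $H^{-1/2} (\partial_i H) H^{-1/2}$, so that $Q \geq 0$. By the chain rule, for a smooth function $a$ of one variable,
\begin{equation}
L [a(y_i)] = a''(y_i) H_{ii} - (y_i - b_i) a'(y_i).
\label{La}
\end{equation}
The function $\psi_0 = \psi - \min \psi$ tends to infinity at infinity, and $L \psi_0 = n - \langle \nabla W(y), y - b \rangle$ is bounded. We use it as a penalty term.

The next lemma is in the spirit of Caffarelli's contraction theorem \cite{caf00}. Constant upper bounds for $H$ appear in \cite{K14, fathi}, and integral bounds in Chen and Klartag \cite{CK26} and Letwin \cite{letwin}. We need a bound that depends on the point.

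\begin{lemma} \label{lem_comp}
Let $\beta: (0,\infty) \to [0,\infty)$ be continuous, and assume that $\nabla^2 W \geq \diag(\beta(y_i))$ in $K$. Let $a: (0,\infty) \to (0,\infty)$ be smooth and convex. Suppose that
$$ I(t) = a(t)^2 \beta(t) - a(t) a''(t) \qquad \text{and} \qquad R_i(t) = a(t) - (t - b_i) a'(t) $$
satisfy $I > \max\{0, R_i\}$ for all $i$. Then $\tau(y) \leq \diag(a(y_i))$ in $K$.
\end{lemma}

\emph{Proof:} Set $A = \diag(a(y_i))$. This matrix and its inverse are bounded on $K$. Let $c$ be the supremum of $\langle H\xi,\xi\rangle/\langle A\xi,\xi\rangle$ over $(u,\xi) \in \RR^n \times S^{n-1}$, which is finite. For $\eps > 0$ the function
$$ \frac{\langle H\xi,\xi\rangle - \eps \psi_0}{\langle A\xi,\xi\rangle} $$
attains its maximum $c_\eps$ at some point $(u_\eps,\xi_\eps)$. As $\eps \to 0$ we have $c_\eps \to c$, and therefore $\eps \psi_0(u_\eps) \to 0$.

The function $\langle (H - c_\eps A)\xi,\xi\rangle - \eps\psi_0$ attains its maximal value, zero, at $(u_\eps,\xi_\eps)$. Varying $\xi$, we see that at this point
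$$ H\xi = c_\eps A \xi + \eps \psi_0 \xi = cA\xi + o(1). $$
Varying $u$, we see that $L$ applied to this function is non-positive there. Now use (\ref{LH}), (\ref{La}), and the inequalities $Q \geq 0$ and $a''(y_i) H_{ii} \leq c\, a''(y_i) a(y_i)$. At $(u_\eps, \xi_\eps)$ we get
\begin{align*}
0 &\geq -\langle H\xi,\xi\rangle + \langle (\nabla^2 W) H\xi, H\xi \rangle + c_\eps \sum_i \xi_i^2 \left[ (y_i - b_i) a'(y_i) - a''(y_i) H_{ii} \right] - \eps L\psi_0 \\
&\geq \sum_i \xi_i^2 \left[ c^2 I(y_i) - c R_i(y_i) \right] - o(1).
\end{align*}
If $c \geq 1$, then $c^2 I - cR_i \geq I - R_i$, which is bounded below by a positive constant on $\overline{K}$. This is a contradiction for small $\eps$. Hence $c < 1$. \hfill $\square$

\medskip For the diagonal entries, the term $Q$ gives a better bound.

\begin{lemma} \label{lem_diag}
Let $\alpha \geq 0$ and assume that $\nabla^2 W \geq \alpha Y^{-2}$ in $K$. Then $\tau_{ii}(y) \leq b_i y_i/(\alpha+1)$ for all $i$ and all $y \in K$.
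\end{lemma}

\emph{Proof:} Let $c = \sup H_{ii}/y_i > 0$, and let $c_\eps$ be the maximum of $(H_{ii} - \eps\psi_0)/y_i$, attained at $u_\eps$. As before, $c_\eps \to c$ and $H_{ii} = cy_i + o(1)$ at $u_\eps$. In particular $H_{ii}(u_\eps)$ stays away from zero. The function $H_{ii} - c_\eps y_i - \eps\psi_0$ is maximal at $u_\eps$, so $\partial_i H_{ii} = c_\eps H_{ii} + \eps \partial_i \psi$ there. Since $\nabla \psi$ is bounded,
$$ Q_{ii} = \left| H^{-1/2} (\partial_i H) H^{-1/2} \right|_{HS}^2 \geq \left( \frac{\partial_i H_{ii}}{H_{ii}} \right)^2 = c^2 + o(1). $$
Also $(H (\nabla^2 W) H)_{ii} \geq \alpha H_{ii}^2/y_i^2 = \alpha c^2 + o(1)$. Applying $L$ at the maximum, we obtain
$$ 0 \geq -cy_i + \alpha c^2 + c^2 + c(y_i - b_i) - o(1). $$
Thus $(\alpha+1) c \leq b_i$. \hfill $\square$

\medskip Denote $\sigma = Y^{-1/2} \tau Y^{-1/2}$, a positive-definite matrix.

\begin{definition}
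Let $\alpha > 0$. A regular measure $\nu$ is {\it $\alpha$-admissible} if $b_i \leq 1$ for all $i$, and if throughout $K$,
$$ \|\sigma\| \leq \frac{1}{\alpha} \qquad \text{and} \qquad \nabla^2 W \geq \alpha \diag\left( y_i^{-2}\, 1_{\{y_i \leq 4\}} \right). $$
\end{definition}

Lemma \ref{lem_diag}, applied with the parameter zero, shows that an $\alpha$-admissible measure satisfies
\begin{equation}
(\sigma^2)_{ii} \leq \|\sigma\| \, \sigma_{ii} \leq 1/\alpha.
\label{sigma2}
\end{equation}

\begin{proposition} \label{prop_gamma}
Let $\alpha > 0$. Let $\nu$ be regular, with $\nabla^2 W \geq \alpha Y^{-2}$ and $b_i \leq 1$ for all $i$. Then $\nu$ is $\alpha$-admissible, and $(\sigma^2)_{ii} \leq 1/(\alpha(\alpha+1))$.
\end{proposition}

\emph{Proof:} Apply Lemma \ref{lem_comp} with $\beta(t) = \alpha/t^2$ and $a(t) = st/\alpha$, where $s > 1$. Then $I = s^2/\alpha > s b_i/\alpha = R_i$. Letting $s \to 1$ gives $\tau \leq Y/\alpha$. By Lemma \ref{lem_diag}, $\sigma_{ii} \leq 1/(\alpha+1)$. \hfill $\square$

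\medskip For the endpoint $p=1$ we will change variables by means of the convex function $h(t) = \sqrt{1+t^2} - 1$, whose derivative is bounded and log-concave on $(0,\infty)$. A very similar stretching of the coordinates is used by Mikulincer and Zadik \cite{MZ}.

\begin{proposition} \label{prop_h}
Let $\nu$ be regular, with $b_i \leq 1$ for all $i$. Assume that $W(y) + \sum_i \log h'(y_i/4)$ is convex. Then $\nu$ is $(1/8)$-admissible.
\end{proposition}

\emph{Proof:} For $t > 0$ set
$$ \beta_0(t) = -(\log h')''(t) = \frac{1+3t^2}{t^2(1+t^2)^2}, \qquad a_0(t) = t + h(t), \qquad r = \frac{1}{\sqrt{1+t^2}}. $$
Then $t \leq a_0 \leq 2t$, $\ 0 < a_0' < 2$, $\ a_0'' = r^3$ and $a_0 - ta_0' = r - 1$. Since $t\sqrt{1+t^2} \leq t^2 + 1/2$,
$$ a_0\beta_0 - a_0'' \geq \frac{1 + 3t^2 - t\sqrt{1+t^2}}{t(1+t^2)^2} \geq \frac{r^2}{2t}. $$
Consequently,
$$ a_0^2\beta_0 - a_0 a_0'' \geq \frac{r^2}{2} \geq r - \frac12 > a_0 - \left(t - \frac{b_i}{4}\right) a_0'. $$
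Hence Lemma \ref{lem_comp} applies with $\beta(t) = \beta_0(t/4)/16$ and $a(t) = 16 a_0(t/4) \leq 8t$, and it yields $\|\sigma\| \leq 8$. Finally, $\beta_0(t) \geq t^{-2}$ for $t \leq 1$, and therefore $\beta(t) \geq t^{-2}$ for $t \leq 4$. \hfill $\square$

\begin{remark} \label{rem_approx}
Regularity is not a real restriction. Let $\nu$ be a probability measure on $\RR^n_+$ with density $\exp(-V(y) - \sum_i B(y_i))$, where $V: \RR^n_+ \to (-\infty,\infty]$ is convex and $B$ is smooth and convex. Assume that all coordinates of its barycenter are smaller than $1$. Exhaust the interior of $\{V < \infty\}$ by an increasing sequence of relatively compact convex sets $K_j$ with smooth boundaries. For large $j$, the barycenter of the normalized restriction of $\nu$ to $K_j$ still has coordinates smaller than $1$.

Near $\overline{K_j}$, mollify $V$ and the locally Lipschitz test function $f$. This preserves the convexity of $V$ and any constant bounds on the partial derivatives of $f$. The functions converge uniformly on $K_j$, and the gradients of the test functions converge boundedly almost everywhere. Thus each variance or entropy inequality below passes from regular measures and smooth functions to the restriction of $\nu$ to $K_j$. It then passes to $\nu$ as $j \to \infty$. For the variance we use monotone convergence in the formula $\Var_\nu(f) = \frac12 \iint (f(y) - f(y'))^2 d\nu d\nu$.
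\end{remark}

\section{Bochner's Formula on the Orthant}
\label{sec_boch}

This section is devoted to Theorem \ref{thm_var}. For a vector field $v$ on $K$ we write $Dv = (\partial_j v_i)_{i,j}$ for its Jacobian matrix, and we set
$$ S = Y^{-1/2} (Dv) Y^{1/2}. $$
The matrix $\tau$ may be large, since the coordinates $y_i$ may be large. In the following lemma only the bounded matrix $\sigma$ appears.

\begin{lemma} \label{lem_key}
Let $\nu$ be regular, with $b_i \leq 1$ for all $i$. Let $v: K \to \RR^n$ be smooth and bounded, with $Dv$ integrable. Let $G: \RR \to [0,\infty)$ be a $C^1$ function, and set $\Theta = \diag(G'(v_i))$. Then
$$ \sum_{i=1}^n \int G(v_i) \left( 1 - \frac{1}{y_i} \right) d\nu \leq \int \Tr(S \sigma \Theta) \, d\nu. $$
\end{lemma}

\emph{Proof:} Apply (\ref{stein}) with $g = G(v_i)/y_i$:
$$ \int G(v_i) \left(1 - \frac{b_i}{y_i}\right) d\nu = \int \left[ G'(v_i) \frac{((Dv)\tau)_{ii}}{y_i} - G(v_i) \frac{\tau_{ii}}{y_i^2} \right] d\nu. $$
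We have $(Dv)\tau = Y^{1/2} S \sigma Y^{1/2}$, so $((Dv)\tau)_{ii}/y_i = (S\sigma)_{ii}$. Discard the last term, use $b_i \leq 1$, and sum over $i$. \hfill $\square$

\medskip Write $\dv_\nu v = \dv v - \langle \nabla W, v \rangle$, and let $N$ be the outer unit normal to $\partial K$. We recall the form of Bochner's inequality that we need.

\begin{lemma} \label{lem_boch}
If $v$ is smooth on $\overline{K}$ and $\langle v, N \rangle = 0$ on $\partial K$, then
$$ \int (\dv_\nu v)^2 d\nu \geq \int \left[ \Tr\left((Dv)^2\right) + \langle (\nabla^2 W) v, v \rangle \right] d\nu. $$
\end{lemma}

\emph{Proof:} A direct computation gives
$$ \dv_\nu\left( (Dv) v \right) = \Tr\left((Dv)^2\right) + \langle (\nabla^2 W) v, v \rangle + \langle v, \nabla \dv_\nu v \rangle. $$
The integral of the last term is $-\int (\dv_\nu v)^2 d\nu$. The integral of the left-hand side is $\int_{\partial K} \langle (Dv)v, N \rangle e^{-W}$. Differentiating $\langle v, N \rangle = 0$ along $v$ gives $\langle (Dv)v, N \rangle = -\langle v, (DN) v \rangle$, which is non-positive since $K$ is convex. \hfill $\square$

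\medskip \emph{Proof of Theorem \ref{thm_var}:} Set $\alpha = k-1$ and $\kappa = k/(k+4)$. Fix $s > 1$, and let $\nu$ be the image of $\mu$ under the map $y_i = x_i^p/(s m_i)$. Its density is $e^{-V(y)} \prod_i y_i^\alpha$ with $V$ convex, and its barycenter is $(1/s,\ldots,1/s)$. Note that $y_i \,\partial/\partial y_i = k x_i\, \partial/\partial x_i$. It therefore suffices to prove that
\begin{equation}
\Var_\nu(f) \leq \sum_{i=1}^n \int \frac{(\partial_i f)^2}{\omega_i} \, d\nu, \qquad \text{where} \quad \omega_i = \alpha \left( \frac{1-\theta}{y_i^2} + \theta \kappa \right),
\label{var_y}
\end{equation}
and then to let $s \to 1$. By Remark \ref{rem_approx}, we may assume that $\nu$ is as in Proposition \ref{prop_gamma}, that $f$ is smooth on $\overline{K}$, and that $\int f d\nu = 0$.

Solve the uniformly elliptic Neumann problem
$$ \dv_\nu (Y \nabla u) = -f \ \text{ in } K, \qquad \langle Y \nabla u, N \rangle = 0 \ \text{ on } \partial K. $$
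The solution is smooth on $\overline{K}$. Set $v = Y \nabla u$. Then
$$ S = Y^{1/2} (\nabla^2 u) Y^{1/2} + \diag(\partial_i u) $$
is symmetric, so $\Tr((Dv)^2) = \Tr(S^2) = |S|_{HS}^2$. Write $\|\cdot\|_2$ for norms in $L^2(\nu)$, using the Hilbert--Schmidt norm for matrices. Lemma \ref{lem_boch} gives
\begin{equation}
\|S\|_2^2 + \alpha \|Y^{-1} v\|_2^2 \leq \|f\|_2^2.
\label{boch2}
\end{equation}
Next, apply Lemma \ref{lem_key} with $G(t) = t^2$. By Proposition \ref{prop_gamma},
$$ |\sigma\Theta|_{HS}^2 = 4 \sum_i v_i^2 (\sigma^2)_{ii} \leq \frac{4|v|^2}{\alpha k}. $$
Hence, by the Cauchy--Schwarz inequality,
$$ \|v\|_2^2 \leq \|v\|_2 \, \|Y^{-1}v\|_2 + \frac{2}{\sqrt{\alpha k}} \|v\|_2 \, \|S\|_2. $$
Together with (\ref{boch2}), this yields
$$ \|v\|_2^2 \leq \left( \frac{1}{\alpha} + \frac{4}{\alpha k} \right) \|f\|_2^2 = \frac{\|f\|_2^2}{\alpha\kappa}. $$
Combining the last bound with (\ref{boch2}) once more, we get $\sum_i \int \omega_i v_i^2 d\nu \leq \|f\|_2^2$. Therefore
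$$ \|f\|_2^2 = \int \langle \nabla f, v \rangle d\nu \leq \|f\|_2 \left( \sum_i \int \frac{(\partial_i f)^2}{\omega_i} d\nu \right)^{1/2}, $$
and (\ref{var_y}) follows. \hfill $\square$

\section{Transportation in Logarithmic Coordinates}
\label{sec_trans}

We now carry out a non-linear version of the preceding argument. Let
$$ G(t) = \begin{cases} t^2/2 & |t| \leq 1, \\ |t| - 1/2 & |t| > 1. \end{cases} $$
Then $|G'| \leq 1$ and $(G')^2 \leq 2G$, and
\begin{equation}
rt \leq G(t) + r^2/2 \qquad \text{for } t \in \RR \text{ and } |r| \leq 1.
\label{young}
\end{equation}
Denote $F(t) = t - 1 - \log t$ for $t > 0$. We begin with two elementary lemmas.

\begin{lemma} \label{lem_matrix}
Let $P$ be a symmetric, positive-definite matrix, and let $M$ be any real matrix with $\|M\| \leq 1/2$. Then $\Tr((P - Id)M) \leq \Tr F(P) + |M|_{HS}^2$.
\end{lemma}

\emph{Proof:} For $|r| \leq 1/2$ we have $\sup_{t>0} [(t-1)r - F(t)] = -r - \log(1-r) \leq r^2$. Apply this to the diagonal entries of $M$ in an orthonormal basis of eigenvectors of $P$. \hfill $\square$

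\begin{lemma} \label{lem_curv}
If $0 < y \leq 3$ and $y + d > 0$, then
$$ d^2 \int_0^1 \frac{1-t}{(y+td)^2} \, 1_{\{y + td \leq 4\}} \, dt \geq \frac{G(d)}{4y}. $$
\end{lemma}

\emph{Proof:} When $d \leq 0$, the left-hand side is at least $d^2/(2y^2) \geq G(d)/(3y)$. When $d > 0$, set $r = \min\{d,1\}$. The left-hand side is at least $\int_0^r (d-s)(y+s)^{-2} ds$. Both factors in the integrand are decreasing, so by Chebyshev's inequality this is at least
$$ \int_0^r (d-s) \, ds \cdot \frac1r \int_0^r \frac{ds}{(y+s)^2} = \frac{G(d)}{y(y+r)} \geq \frac{G(d)}{4y}. $$
\hfill $\square$

\medskip Let $\nu$ be $\alpha$-admissible, and let $f$ be smooth on $\overline{K}$ with $\int e^f d\nu = 1$. Set $d\rho = e^f d\nu$ and $\cE = \Ent_\nu(e^f) = \int f d\rho$. Write $\log y = (\log y_1,\ldots,\log y_n)$. We transport the law of $\log y$, rather than that of $y$, to $\rho$.

By Brenier's theorem there is a convex, Lipschitz function $\Phi: \RR^n \to \RR$ whose gradient pushes the image of $\nu$ under $\log$ forward to $\rho$. The two densities are smooth and bounded away from zero and infinity on the bounded open sets $\log K$ and $K$, and the target $K$ is convex. By Caffarelli's regularity theorem \cite{caf92} (see also \cite[Chapter 4]{villani}), $\Phi$ is smooth in $\log K$, with a positive-definite Hessian. Define
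$$ T(y) = \nabla\Phi(\log y), \qquad v(y) = T(y) - y \qquad \qquad (y \in K). $$
Then $T: K \to K$ is smooth and pushes $\nu$ forward to $\rho$. The Hessian of a convex function is locally integrable on $\RR^n$, so $Dv$ is integrable on $K$. Since $DT = (\nabla^2 \Phi) Y^{-1}$, the matrix
$$ P = Y^{-1/2} (DT) Y^{1/2} = Y^{-1/2} (\nabla^2\Phi) Y^{-1/2} $$
is symmetric and positive-definite. The matrix $S$ associated with $v$ is $P - Id$. The change of variables formula is
\begin{equation}
f(T) = W(T) - W - \log\det P.
\label{MA}
\end{equation}

The first step in the next proof is standard, see Talagrand \cite{tal96} and Cordero-Erausquin \cite{cordero}. The new point is the use of the term $\Tr F(P)$ through Lemma \ref{lem_key}.

\begin{lemma} \label{lem_lower}
$\displaystyle \quad \cE \geq \frac{\alpha}{24} \sum_{i=1}^n \int G(v_i) \, d\nu.$
\end{lemma}

\emph{Proof:} Denote $\Delta = W(T) - W - \langle \nabla W, v \rangle$. Since $\dv v = \Tr(P - Id)$, we may rewrite (\ref{MA}) as
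$$ f(T) = \Delta + \Tr F(P) - \dv_\nu v. $$
The boundary trace of the $W^{1,1}$ map $T$ takes values in the convex set $\overline{K}$. Hence $\langle v, N \rangle \leq 0$ on $\partial K$, and $\int \dv_\nu v \, d\nu \leq 0$. Consequently,
\begin{equation}
\cE = \int f(T) \, d\nu \geq \int \left[ \Delta + \Tr F(P) \right] d\nu.
\label{above}
\end{equation}
By Taylor's formula, admissibility and Lemma \ref{lem_curv},
\begin{equation}
\Delta \geq \alpha \sum_i \frac{G(v_i)}{4y_i} \, 1_{\{y_i \leq 3\}}.
\label{near}
\end{equation}
Next, set $\Theta = \diag(G'(v_i))$ and $M = \alpha\sigma\Theta/4$. Then $\|M\| \leq 1/4$, and by (\ref{sigma2}),
$$ |M|_{HS}^2 = \frac{\alpha^2}{16} \sum_i G'(v_i)^2 (\sigma^2)_{ii} \leq \frac{\alpha}{8} \sum_i G(v_i). $$
Lemma \ref{lem_key} and Lemma \ref{lem_matrix} now give
$$ \frac{\alpha}{4} \sum_i \int G(v_i) \left(1 - \frac{1}{y_i}\right) d\nu \leq \int \Tr F(P) \, d\nu + \frac{\alpha}{8} \sum_i \int G(v_i) \, d\nu. $$
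Substituting this and (\ref{near}) into (\ref{above}), we obtain
$$ \cE \geq \alpha \sum_i \int G(v_i) \left[ \frac18 - \frac{1_{\{y_i > 3\}}}{4y_i} \right] d\nu \geq \frac{\alpha}{24} \sum_i \int G(v_i) \, d\nu. $$
\hfill $\square$

\medskip The opposite bound follows from displacement convexity, as in Otto and Villani \cite{OV}.

\begin{lemma} \label{lem_upper}
$\displaystyle \quad \cE \leq \int \langle \nabla f(T), v \rangle \, d\nu.$
\end{lemma}

\emph{Proof:} For $0 < t < 1$ let $T_t(y) = y + tv(y) \in K$. In the variable $u = \log y$, the map $T_t$ is the gradient of the strictly convex function $(1-t)\sum_i e^{u_i} + t\Phi(u)$. It is therefore injective. Set
$$ J_t = e^{f(T_t) - W(T_t) + W} \det DT_t. $$
Then $\int J_t d\nu = \rho(T_t(K)) \leq 1$, so $\int \log J_t \, d\nu \leq 0$ by Jensen's inequality. On the other hand, $W$ is convex and
$$ \log\det DT_t = \log\det((1-t) Id + tP) \geq t \log\det P. $$
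Hence (\ref{MA}) gives $\log J_t \geq f(T_t) - t f(T)$. It follows that $\int f(T_t) d\nu \leq t\cE$, that is,
$$ (1-t)\cE \leq \int [f(T) - f(T_t)] \, d\nu. $$
Divide by $1-t$ and let $t \to 1$. \hfill $\square$

\begin{proposition} \label{prop_ent}
Let $\nu$ be $\alpha$-admissible, and let $f$ be smooth on $\overline{K}$ with $|\partial_i f| \leq \alpha/48$ for all $i$. Then
$$ \Ent_\nu(e^f) \leq \frac{48}{\alpha} \int |\nabla f|^2 e^f d\nu. $$
\end{proposition}

\emph{Proof:} We may assume that $\int e^f d\nu = 1$. By Lemma \ref{lem_upper}, (\ref{young}) and Lemma \ref{lem_lower},
$$ \cE \leq \sum_i \int \left[ \frac{\alpha}{48} G(v_i) + \frac{24}{\alpha} (\partial_i f)^2(T) \right] d\nu \leq \frac{\cE}{2} + \frac{24}{\alpha} \int |\nabla f|^2 d\rho. $$
\hfill $\square$

\medskip \emph{Proof of Theorem \ref{thm_ent}:} Use the variables $y_i = x_i^p/(sm_i)$ with $s = 1.01$, and let $\alpha = k-1 = k(1-p)$. Then
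$$ \left| \frac{\partial f}{\partial y_i} \right| = s k\, m_i x_i^{1-p} |\partial^i f| \leq \frac{s\alpha}{50} \leq \frac{\alpha}{48}. $$
Since $48 s^2 \leq 50$, the theorem follows from Proposition \ref{prop_gamma}, Proposition \ref{prop_ent} and Remark \ref{rem_approx}. \hfill $\square$

\medskip The same argument handles the endpoint $p = 1$ when the potential is increasing.

\begin{proposition} \label{prop_end}
Let $\mu$ be a probability measure on $\RR^n_+$ with density $e^{-\vphi}$, where $\vphi$ is convex and increasing. Denote $m_i = \int x_i \, d\mu$. If $f$ is bounded and locally Lipschitz, with $m_i |\partial^i f| \leq 1/3840$ for all $i$, then
$$ \Ent_\mu(e^f) \leq 38400 \sum_{i=1}^n m_i^2 \int |\partial^i f|^2 e^f d\mu. $$
\end{proposition}

\emph{Proof:} Substitute $x_i = 40\, m_i\, h(y_i/4)$, and let $\nu$ be the law of $y$. Its density is proportional to $e^{-V(y)} \prod_i h'(y_i/4)$, where $V(y) = \vphi(x)$. The function $V$ is convex, because $h$ is convex and $\vphi$ is convex and increasing. The inverse function $h^{-1}(t) = \sqrt{t^2+2t}$ is concave, so
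$$ \int y_i \, d\nu \leq 4h^{-1}(1/40) = 9/10. $$
By Proposition \ref{prop_h} and Remark \ref{rem_approx}, the conclusion of Proposition \ref{prop_ent} holds for $\nu$ with $\alpha = 1/8$. It remains to note that $0 \leq dx_i/dy_i \leq 10 m_i$. \hfill $\square$

\section{Two Examples}
\label{sec_ex}

In this section we justify the claims of optimality made in the Introduction. We work in the variables $y_i = x_i^p$, and we set $\alpha = k-1$.

\medskip The first example is a thin tube around the diagonal. Let $q = n\alpha + 1$. For $\eps > 0$, consider the probability measure on $\RR^n_+$ whose density is proportional to
$$ \prod_{i=1}^n y_i^{\alpha} e^{-q y_i/n} \, 1_{\{|y_i - y_1| < \eps\}}. $$
It corresponds to a $p$-convex potential. As $\eps \to 0$ it converges, together with all moments, to the law of $(Z,\ldots,Z)$, where $Z$ has density proportional to $t^{q-1} e^{-qt}$. Here $\EE Z = 1$ and $\Var(Z) = 1/q$. Thus, in the limit, $m_i = 1$, and the function $f = \sum_i y_i$ satisfies
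$$ \frac{\Var(f)}{\EE |\nabla f|^2} = \frac{n}{n\alpha+1} \ \xrightarrow{\ n \to \infty\ } \ \frac{1}{\alpha}. $$
It follows that the factor $1 + 4/k$ in (\ref{eq_var1}) cannot be replaced by a number smaller than $1$. Since $f$ is linear, the covariance matrix has an eigenvalue close to $1/\alpha$, which explains the comparison with \cite{BK} in the Introduction. Taking $\alpha = 0$ shows that without monotonicity there is no dimension-free inequality of the form (\ref{eq_var1}) for $k=1$.

By linearization, the constant in Theorem \ref{thm_ent} is at least $k^2/(2(k-1))$. Furthermore, $\exp(\lambda \sum_i y_i)$ is not integrable for $\lambda \geq \alpha + 1/n$. If an entropy inequality held for all bounded $f$ with $\max_i |\partial f/\partial y_i| \leq \lambda$, then Herbst's argument, applied to truncations of $\sum_i y_i$, would show that this function is integrable. Hence the threshold $(1-p)/50$ in Theorem \ref{thm_ent} cannot be replaced by a number larger than $1-p$.

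\medskip The second example is $\vphi(x) = x^p + const$ in dimension one, for which $y$ has density proportional to $y^{\alpha} e^{-y}$. Suppose that $\Var(f) \leq \EE[ w(y) f'(y)^2]$ for all smooth $f$. Fix a non-zero smooth function $\chi$ supported in $[1,2]$, and test with $\chi(y/\delta)$ for small $\delta$ and with $\chi(y-R)$ for large $R$. The density varies by a bounded factor on the support of each test function. Hence the average of $w$ over $[\delta,2\delta]$ is at least $c\delta^2$, and its average over $[R+1,R+2]$ is at least $c$, where $c > 0$ depends only on $k$. The weight in (\ref{var_y}) with $\theta = 1/2$ has precisely these orders of magnitude.

\begin{remark}
The Brascamp--Lieb inequality for $e^{-\psi}$ reads $\Var_\nu(f) \leq \int \langle \tau \nabla f, \nabla f \rangle d\nu$, see \cite{K14, fathi}. Thus Proposition \ref{prop_gamma} also gives, in the setting of Theorem \ref{thm_var},
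$$ \Var_\mu(f) \leq \frac{k^2}{k-1} \sum_{i=1}^n m_i \int x_i^{2-p} \, |\partial^i f|^2 d\mu. $$
By the first example, this is the best possible dimension-free constant for every $k > 1$. The same is therefore true of the bound $\|\sigma\| \leq 1/\alpha$ in Proposition \ref{prop_gamma}.
\end{remark}

\section{Restoring the Signs}
\label{sec_signs}

Let $\mu$ be as in Theorem \ref{thm_unc}, and let $\mu_+$ be its normalized restriction to $\RR^n_+$. We write $x_i = \eps_i z_i$, where $\eps$ is uniform on $\{-1,1\}^n$ and $z$ is independent of $\eps$, with law $\mu_+$. Apply Theorem \ref{thm_ent} when $p<1$, and Proposition \ref{prop_end} when $p=1$. We obtain $c_0, C_0 > 0$, depending only on $p$, such that for any bounded, locally Lipschitz $g$ with $\max_i m_i z_i^{1-p} |\partial^i g| \leq c_0$,
\begin{equation}
\Ent_{\mu_+}(e^g) \leq C_0 \sum_i m_i^2 \int z_i^{2-2p} \, |\partial^i g|^2 e^g \, d\mu_+.
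\label{orthant}
\end{equation}
It is cheap to change the sign of a coordinate only when that coordinate is small. The plan is to show that these sign changes suffice. Set $\ell = 1 + C_0 c_0 + (\log 9)/c_0$, and define the random set
$$ J = \left\{ i \, ; \, z_i \leq r_i \right\}, \qquad \text{where} \quad r_i = (\ell m_i)^{1/p}. $$
For $p=1$, an estimate of the following type appears in \cite{BN}.

\begin{lemma} \label{lem_spread}
For any $U \subseteq \{1,\ldots,n\}$ we have $\PP(U \cap J = \emptyset) \leq 9^{-|U|}$.
\end{lemma}

\emph{Proof:} Let $g = \sum_{i \in U} \min\{z_i^p/m_i, \ell\}$, so that $\EE g \leq |U|$. For $0 < \lambda \leq c_0$, inequality (\ref{orthant}) gives $\Ent(e^{\lambda g}) \leq C_0 \lambda^2 |U| \, \EE e^{\lambda g}$. Equivalently, the derivative of $\lambda^{-1} \log \EE e^{\lambda g}$ is at most $C_0 |U|$. Hence $\log \EE e^{c_0 g} \leq (c_0 + C_0c_0^2)|U|$. If $U \cap J = \emptyset$ then $g = \ell |U|$, and the lemma follows from Markov's inequality. \hfill $\square$

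\medskip Let $\cF_1$ be the $\sigma$-algebra generated by $\eps$. Let $\cF_2$ be the $\sigma$-algebra generated by $z$ and by the variables $\eps_i 1_{\{i \notin J\}}$. We write $\EE_1, \EE_2$ for the corresponding conditional expectations. Thus $\EE_2$ averages over the signs of the small coordinates.

\begin{lemma} \label{lem_hyper}
If $g$ depends only on $\eps$, then $\|\EE_2\, g\|_{L^4} \leq \|g\|_{L^2}$.
\end{lemma}

\emph{Proof:} Expand $g = \sum_U \hat{g}(U) \eps^U$, where $\eps^U = \prod_{i \in U} \eps_i$. Then $\EE_2\, g = \sum_U \hat{g}(U) \eps^U 1_{\{U \cap J = \emptyset\}}$. Write $\sum'$ for a sum over all quadruples $U_1,\ldots,U_4$ with $\eps^{U_1} \cdots \eps^{U_4} \equiv 1$. Since $|\bigcup_j U_j| \geq \sum_j |U_j|/4$, Lemma \ref{lem_spread} gives
\begin{align*}
\EE (\EE_2\, g)^4 &= {\sum}' \ \PP\Big( J \cap \bigcup_j U_j = \emptyset \Big) \prod_{j=1}^4 \hat{g}(U_j) \\
&\leq {\sum}' \ \prod_{j=1}^4 3^{-|U_j|/2} |\hat{g}(U_j)| = \EE \Big( \sum_U 3^{-|U|/2} |\hat{g}(U)| \eps^U \Big)^4.
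\end{align*}
By Bonami's hypercontractive inequality \cite{bonami}, the last expression is at most $(\sum_U \hat{g}(U)^2)^2$. \hfill $\square$

\medskip We now apply the usual duality between hypercontractivity and entropy inequalities, see e.g.\ \cite{CC}.

\begin{lemma} \label{lem_factor}
Let $\phi$ be a measurable function on $\RR^n$, bounded away from zero and infinity. Set $\phi_j = \EE_j \phi$. Then
$$ \Ent(\phi) \leq 2 \left[ \Ent(\phi) - \Ent(\phi_1) \right] + 3 \left[ \Ent(\phi) - \Ent(\phi_2) \right]. $$
\end{lemma}

\emph{Proof:} We may assume that $\EE\phi = 1$. By H\"older's inequality and Lemma \ref{lem_hyper},
$$ \EE\left[ \phi_1^{1/2} \phi_2^{3/4} \right] = \EE\left[ \EE_2\big(\phi_1^{1/2}\big) \, \phi_2^{3/4} \right] \leq \big\| \phi_1^{1/2} \big\|_{L^2} \big\| \phi_2^{3/4} \big\|_{L^{4/3}} = 1. $$
The variational formula for the entropy then gives
$$ \Ent(\phi) \geq \EE\left[ \phi \log\big( \phi_1^{1/2} \phi_2^{3/4} \big) \right] = \frac12 \Ent(\phi_1) + \frac34 \Ent(\phi_2), $$
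which is the required inequality. \hfill $\square$

\medskip \emph{Proof of Theorem \ref{thm_unc}:} Take $c_p = c_0$, and apply Lemma \ref{lem_factor} with $\phi = e^f$. The difference $\Ent(\phi) - \Ent(\phi_j)$ is the expected entropy of $\phi$ conditionally on $\cF_j$. For $j=1$ we use (\ref{orthant}) in each orthant. Since $m_i |x_i|^{1-p} \leq w_i$,
$$ \Ent(\phi) - \Ent(\phi_1) \leq C_0 \sum_i \int w_i^2 |\partial^i f|^2 e^f d\mu. $$
For $j=2$, set $g = e^{f/2}$, and let $g^{(i)}$ be obtained from $g$ by changing the sign of $x_i$. Gross's log-Sobolev inequality \cite{gross} on the discrete cube $\{-1,1\}^J$ gives
$$ \Ent(\phi) - \Ent(\phi_2) \leq \frac12 \sum_i \int_{\{|x_i| \leq r_i\}} \big( g - g^{(i)} \big)^2 d\mu. $$
On a line parallel to the $i^{th}$ axis, the density $\eta(t)$ of $\mu$ is even and non-increasing in $|t|$. Hence, along this line,
$$ \int_{-r_i}^{r_i} (g(t) - g(-t))^2 \eta(t) dt \leq \int_{-r_i}^{r_i} 2|t| \int_{-|t|}^{|t|} g'(s)^2 \eta(s) \, ds \, dt \leq 2r_i^2 \int_{\RR} g'(s)^2 \eta(s) \, ds. $$
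Since $r_i \leq \ell^{1/p} w_i$, we conclude that
$$ \Ent(\phi) - \Ent(\phi_2) \leq \frac{\ell^{2/p}}{4} \sum_i \int w_i^2 |\partial^i f|^2 e^f d\mu. $$
This proves (\ref{eq_unc}) with $C_p = 2C_0 + \ell^{2/p}$.

For a compactly supported Lipschitz function $f$, the Poincar\'e inequality follows by applying (\ref{eq_unc}) to $tf$ and letting $t \to 0$. A general locally Lipschitz function is first truncated to a bounded one, and then multiplied by a cutoff function $\chi(x/R)$. The error tends to zero as $R \to \infty$, because $w_i |\partial^i [\chi(x/R)]| = O(R^{-p})$. \hfill $\square$

\medskip \emph{Proof of Corollary \ref{cor_tal}:} An unconditional convex function is increasing on $\RR^n_+$. Hence Theorem \ref{thm_unc} applies with $p=1$, and $w_i = m_i \leq 1$ by isotropicity. We follow the Hamilton--Jacobi argument of Bobkov, Gentil and Ledoux \cite{BGL}. For a bounded Borel function $g$ and $t > 0$ set
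$$ Q_t g(x) = \inf_{z \in \RR^n} \Big[ g(z) + t \sum_i G\Big( \frac{x_i - z_i}{t} \Big) \Big]. $$
This function is bounded, it is Lipschitz in $(t,x)$, and $|\partial^i Q_t g| \leq 1$. By the convexity of $G$ we have $Q_{t+s} = Q_s Q_t$, and hence
$$ Q_{t+s} g(x) \leq Q_t g(x - s\xi) + s \sum_i G(\xi_i) \qquad \qquad (\xi \in \RR^n). $$
Choosing $\xi = \nabla Q_t g(x)$ shows that $\partial_t Q_t g \leq -|\nabla Q_t g|^2/2$ almost everywhere.

Let $\lambda = \min\{c_1, 1/(2C_1)\}$, where $c_1, C_1$ are the constants of Theorem \ref{thm_unc} for $p=1$. Set $Z(t) = \int e^{\lambda t Q_t g} d\mu$. By (\ref{eq_unc}), for almost every $t \in (0,1]$,
$$ t^2 Z(t) \frac{d}{dt} \frac{\log Z(t)}{t} = \Ent_\mu\big( e^{\lambda t Q_t g} \big) + \lambda t^2 \int (\partial_t Q_t g) \, e^{\lambda t Q_t g} d\mu \leq 0. $$
Since $Q_t g \leq g$, comparing $t = 1$ with $t \to 0$ yields
\begin{equation}
\int e^{\lambda Q_1 g} d\mu \leq \exp\Big( \lambda \int g \, d\mu \Big).
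\label{dual}
\end{equation}
Apply (\ref{dual}) to $Q_1 g$ and to $-Q_1 g$, and multiply the two inequalities. As $Q_1(-Q_1 g) \geq -g$, we obtain Maurey's property $(\tau)$:
$$ \int e^{\lambda Q_2 g} d\mu \int e^{-\lambda g} d\mu \leq 1. $$
Now let $g$ equal $0$ on $A$ and $t/4$ outside $A$. Suppose that $d \in \RR^n$ satisfies $2\sum_i G(d_i/2) < t/4$. Separating the coordinates with $|d_i| \leq 2$ from the others shows that $d \in \sqrt{t} B_2^n + tB_1^n$. Hence $Q_2 g \geq t/4$ outside $A + \sqrt{t}B_2^n + tB_1^n$, and (\ref{two_level}) follows with $c = \lambda/4$. \hfill $\square$

\begin{remark} \label{rem_open}
Inequality (\ref{dual}) is the dual form of the transport inequality
$$ \inf \, \EE \sum_i G(X_i - X_i') \leq \lambda^{-1} \int \log \frac{d\rho}{d\mu} \, d\rho, $$
where the infimum runs over all couplings $(X,X')$ of $\mu$ and a probability measure $\rho \ll \mu$. Up to constants, this is the best cost that is valid for all isotropic, unconditional, log-concave measures, as the product exponential measure shows. The conjecture of \cite{LW} asks for more: a cost adapted to $\mu$, namely the Legendre transform of its logarithmic Laplace transform. Our argument does not reach it, since Lemma \ref{lem_comp} sees the size of $\nu$ only through its barycenter and cannot detect tails lighter than exponential. We also do not know the exact constant in (\ref{eq_var1}), and we have not tried to optimize the constants in Theorem \ref{thm_unc}.
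\end{remark}

\begin{thebibliography}{99}
\small

\bibitem{BK} Balasubramanian, K., Kasiviswanathan, S., {\it A dimension-free bound on the Poincar\'e constant of isotropic log-concave measures.} arXiv:2610.07728.

\bibitem{BB} Berman, R., Berndtsson, B., {\it Real Monge--Amp\`ere equations and K\"ahler--Ricci solitons on toric log Fano varieties.} Ann. Fac. Sci. Toulouse Math. 22 (2013).

\bibitem{BKL} Bizeul, P., Klartag, B., Lehec, J., {\it Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture.} arXiv:2610.05474.

\bibitem{BGL} Bobkov, S., Gentil, I., Ledoux, M., {\it Hypercontractivity of Hamilton--Jacobi equations.} J. Math. Pures Appl. 80 (2001).

\bibitem{BL} Bobkov, S., Ledoux, M., {\it Poincar\'e's inequalities and Talagrand's concentration phenomenon for the exponential distribution.} Probab. Theory Related Fields 107 (1997).

\bibitem{BN} Bobkov, S., Nazarov, F., {\it On convex bodies and log-concave probability measures with unconditional basis.} Lecture Notes in Math. 1807, Springer (2003).

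\bibitem{bonami} Bonami, A., {\it \'Etude des coefficients de Fourier des fonctions de $L^p(G)$.} Ann. Inst. Fourier 20 (1970).

\bibitem{caf92} Caffarelli, L., {\it The regularity of mappings with a convex potential.} J. Amer. Math. Soc. 5 (1992).

\bibitem{caf00} Caffarelli, L., {\it Monotonicity properties of optimal transportation and the FKG and related inequalities.} Comm. Math. Phys. 214 (2000).

\bibitem{CC} Carlen, E., Cordero-Erausquin, D., {\it Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities.} Geom. Funct. Anal. 19 (2009).

\bibitem{CK26} Chen, Y., Klartag, B., {\it Digesting the proof of the sharp thin-shell inequality.} arXiv:2607.23307.

\bibitem{cordero} Cordero-Erausquin, D., {\it Transport inequalities for log-concave measures, quantitative forms, and applications.} Canad. J. Math. 69 (2017).

\bibitem{CG} Cordero-Erausquin, D., Gozlan, N., {\it Transport proofs of weighted Poincar\'e inequalities for log-concave distributions.} Bernoulli 23 (2017).

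\bibitem{CK} Cordero-Erausquin, D., Klartag, B., {\it Moment measures.} J. Funct. Anal. 268 (2015).

\bibitem{fathi} Fathi, M., {\it Stein kernels and moment maps.} Ann. Probab. 47 (2019).

\bibitem{gross} Gross, L., {\it Logarithmic Sobolev inequalities.} Amer. J. Math. 97 (1975).

\bibitem{K13} Klartag, B., {\it Poincar\'e inequalities and moment maps.} Ann. Fac. Sci. Toulouse Math. 22 (2013). Theorem numbers refer to arXiv:1104.2791.

\bibitem{K14} Klartag, B., {\it Logarithmically-concave moment measures I.} Lecture Notes in Math. 2116, Springer (2014).

\bibitem{KM} Kolesnikov, A., Milman, E., {\it Riemannian metrics on convex sets with applications to Poincar\'e and log-Sobolev inequalities.} Calc. Var. Partial Differential Equations 55 (2016).

\bibitem{LW} Lata{\l}a, R., Wojtaszczyk, J. O., {\it On the infimum convolution inequality.} Studia Math. 189 (2008).

\bibitem{letwin} Letwin, B., {\it The KLS constant is $O(\log^{1/4} n)$.} arXiv:2607.24164.

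\bibitem{maurey} Maurey, B., {\it Some deviation inequalities.} Geom. Funct. Anal. 1 (1991).

\bibitem{MZ} Mikulincer, D., Zadik, I., {\it A dimension-free bound for isoperimetry of unconditional log-concave measures.} arXiv:2609.38295.

\bibitem{openai} OpenAI, {\it A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures.} Preprint (2026), github.com/openai/math.

\bibitem{OV} Otto, F., Villani, C., {\it Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality.} J. Funct. Anal. 173 (2000).

\bibitem{tal91} Talagrand, M., {\it A new isoperimetric inequality and the concentration of measure phenomenon.} Lecture Notes in Math. 1469, Springer (1991).

\bibitem{tal96} Talagrand, M., {\it Transportation cost for Gaussian and other product measures.} Geom. Funct. Anal. 6 (1996).

\bibitem{villani} Villani, C., {\it Topics in Optimal Transportation.} Amer. Math. Soc. (2003).

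\end{thebibliography}

\end{document}
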